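\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{prop}{Proposition}[section]
\newtheorem{dfn}[prop]{Definition}
\newtheorem{theo}[prop]{Theorem}
\newtheorem{rem}[prop]{Remark}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{exam}[prop]{Example}
\newcommand{\Z}{{\bf Z}}
\newcommand{\R}{{\bf R}}
\newcommand{\C}{{\bf C}}
\newcommand{\T}{{\bf T}}
\newcommand{\PP}{{\bf P}}
\newcommand{\Sp}{{\bf S}}
\newcommand{\K}{{\cal K}}
\newcommand{\F}{{\cal F}}
\newcommand{\oM}{\overline{M}}
\newcommand{\oN}{\overline{N}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\colim}{\operatorname*{colim}}
\newcommand{\hocolim}{\operatorname*{hocolim}}
\newcommand{\pf}{\noindent{\em Proof.} }
\newcommand{\epf}{\hfill $\Box$\medskip}

\title{On Mirror Duality for Orientifolds of Calabi-Yau Complete Intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

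\begin{abstract}
Mirror symmetry is expected to turn a real structure on a Calabi-Yau variety $V$ into a holomorphic involution of its mirror $W$, and to identify the $KR$-theories of the two involutions. We prove this, with integer coefficients, for the complete intersections defined by dual nef-partitions in any dimension and codimension. The involutions are monomial, and $V$ is taken near the toric large complex structure limit. In particular, the $KR$-theory of a complete intersection obtained by Viro's patchworking is the twisted $KO$-theory of its mirror. The twist is the sum of the toric divisors that correspond to the negative coefficients.
\end{abstract}

\section{Introduction}

The duality of nef-partitions \cite{borisov} produces pairs $(V,W)$ of $n$-dimensional Calabi-Yau complete intersections in toric varieties which are expected to be mirror to each other. The relation $h^{p,q}(V)=h^{n-p,q}(W)$ for these pairs was studied by Batyrev and Borisov in \cite{bb}, and they proved it for all string-theoretic Hodge numbers in \cite{bb.string}.

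Mirror symmetry should also act on {\em orientifolds}. It should associate with an anti-holomorphic involution $\kappa$ of $V$ a holomorphic involution $\iota$ of $W$ \cite{aahv,bh}. The charges of D-branes on an orientifold lie in Atiyah's $KR$-theory \cite{atiyah,witten,hori}. One is therefore led to expect isomorphisms
\begin{equation}
KR^k(V,\kappa)\cong KR^{k+s}(W,\iota)
\label{kr.dual}
\end{equation}
for some shift $s$, up to a twist. For $\iota={\rm id}$ the right hand side is the $KO$-theory of $W$. So (\ref{kr.dual}) predicts that the real vector bundles on $W$ can be read off from a real form of $V$. These groups contain $2$-torsion even when both varieties have torsion free cohomology, and they are not determined by Hodge numbers.

Isomorphisms of type (\ref{kr.dual}) have been obtained by T-duality for tori \cite{hori,dmr,rosenberg}; see also \cite{baraglia}. For toric Calabi-Yau varieties, the closest results we know relate the mod $2$ cohomology of a real locus to the mirror \cite{cbm,ap,mr}. The analogous question for complex $K$-theory is discussed in \cite{bk,treumann}.

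Our aim is to prove (\ref{kr.dual}) for nef-partitions. Let $\Delta_1,\ldots,\Delta_r\subset M_\R$ be a nef-partition, and $\iota$ an involution of the lattice $M$ which permutes the $\Delta_i$. We assume that $\iota$ preserves the projective simplicial fans chosen for the two ambient spaces. Put
\[ q=\dim\{m\in M_\R \mid \iota m=-m\}-\#\{\mbox{transpositions of the indices $i$ under $\iota$}\}. \]
Let $V$ be given by the equations
\begin{equation}
f_i=-1+\sum_{m\in\Delta_i}\varepsilon_m\,t^{\lambda(m)}X^m=0,\qquad i=1,\ldots,r.
\label{eqV}
\end{equation}
Here $m$ runs over the generators of the fan of the mirror ambient space, $\lambda$ is strictly convex on this fan, $\varepsilon_m=\pm1$, and $\lambda$ and $\varepsilon$ are $\iota$-invariant. Let $\kappa$ be the composition of $\iota$ with complex conjugation. Let $W$ be any quasi-smooth complete intersection in the dual family with $\iota$-invariant coefficients. Each $m$ defines a toric divisor ${\bf D}(m)$ in the ambient space of $W$, and we set
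\[ L_\varepsilon={\cal O}\Big(\sum_{\varepsilon_m=-1}{\bf D}(m)\Big). \]
Both $V$ and $W$ are regarded as orbifolds. The twisted group $KR^k(W;L)$ is the reduced $KR^{k+2}$ of the Thom space of $L$, and $KR_k$ is the dual homology theory (see section 2).

\begin{theo}
For all sufficiently small $t>0$ and all $k\in\Z$ there are isomorphisms
\[ KR^k(V,\kappa)\cong KR_{n-2q-k}(W,\iota;L_\varepsilon) \]
which are linear over $KO^*(pt)$. If $W$ is a manifold, then
\[ KR^k(V,\kappa)\cong KR^{k+n-2q}(W,\iota;L_\varepsilon). \]
\label{main}
\end{theo}

For $\iota={\rm id}$ there is no invariance condition, so the next statement applies to every nef-partition, all $MPCP$-desingularizations and all signs.

\begin{coro}
Let $\kappa$ be complex conjugation. Then
\[ KR^k(V)\cong KO_{n-k}(W;L_\varepsilon). \]
If $W$ is a manifold and $c_1(L_\varepsilon|_W)$ is even, then $KR^k(V)\cong KO^{k+n}(W)$.
\label{typeI}
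\end{coro}

The result is topological, and we do not compare categories of branes. Nor do we treat non-monomial involutions, or the chambers of the real parameter space which contain none of the varieties (\ref{eqV}).

The proof carries out the T-duality of \cite{syz} on a diagram of tori, without constructing a torus fibration. The diagram is a variant of the skeleta in \cite{fltz,rstz}, and we reach it by a tropical localization in the spirit of \cite{mikhalkin}. It is indexed by pairs of orthogonal cones. Such pairs appear in the Hodge-theoretic arguments of \cite{bm,hl,mr}.
\medskip

Section 2 collects what we need about $KR$-theory. In section 3 we pass from nef-partitions to dual cones and state the duality in that generality. The diagram of tori is constructed in section 4. In section 5 we prove a Poincar\'e duality for its indexing poset, and in section 6 we dualize the tori. Section 7 contains the proof of Theorem \ref{main}. In section 8 we apply it to algebraic $K$-theory, to threefolds and to the quintic.

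\section{Basic facts on $KR$-theory}

We write $C_2$ for the group of order two and $[k]$ for the $k$-fold suspension. Limits and colimits of spectra are homotopy limits and colimits. Let ${\cal C}$ be the stable $\infty$-category of $KU$-modules with an action of $C_2$ which is semilinear with respect to complex conjugation on $KU$. A morphism of ${\cal C}$ is an equivalence if it becomes one after forgetting the action. The $KU$-linear dual is denoted by $(\;)^\vee$.

Let $G$ be a compact Lie group with an involution, and $Q$ a $G$-space with a compatible involution. Denote by $\K_G(Q)$ the spectrum of representable $G$-equivariant complex $K$-theory of $Q$. Pulling back by the involution and conjugating makes it an object of ${\cal C}$. The functor $\K_G$ inverts weak $G$-equivalences, sends homotopy colimits to limits, and has natural exterior products. It depends only on the stack $X=[Q/G]$ with its involution, so we also write $\K(X)$, and similarly for pairs.

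A complex vector bundle on $X$ is called {\em Real} if it carries an anti-linear lift of the involution, and {\em linearized} if it carries a linear one. The following is known \cite{atiyah,atiyah2,as,karoubi}:

\begin{theo}
{\rm (i)} If $X$ is a compact orbifold, then $\pi_{-k}\,\K(X)^{hC_2}$ is the equivariant $KR$-group $KR^k(X)=KR^k_G(Q)$.

{\rm (ii)} If $E$ is a Real bundle, then $\K(E,E\setminus X)\simeq\K(X)$. In particular, let $U$ be a real representation of $C_2$ in which $1$ and $-1$ have multiplicities $u_+$ and $u_-$. Then $KU\otimes S^U\simeq KU[u_+-u_-]$.
\label{known}
\end{theo}

\begin{dfn}
{\rm Let $L$ be a linearized line bundle on $X$. Its square roots form a $\{\pm1\}$-gerbe over $X$ with an involution. We denote by $\K(X;L)$ the summand of the $K$-theory of this gerbe on which $-1$ acts as $-1$, and we put
\[ KR^k(X;L)=\pi_{-k}\,\K(X;L)^{hC_2},\qquad KR_k(X;L)=\pi_k\big(\K(X;L)^\vee\big)^{hC_2}. \]
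For the trivial involution and linearization we write $KO$ instead of $KR$.}
\end{dfn}

These groups do not change when $L$ is multiplied by the square of a linearized line bundle. On a manifold, $KO^*(X;L)$ and $KO_*(X;L)$ are the usual $KO$-cohomology and $KO$-homology twisted by $w_2(L)$. Let ${\rm sgn}$ be the trivial line bundle linearized by $-1$.

\begin{prop}
{\rm (i)} If $E$ is a linearized bundle of rank $r$, then
\[ \K(E,E\setminus X;L)\simeq\K(X;L\otimes\det E)[-2r]. \]

{\rm (ii)} $\K(X;L\otimes{\rm sgn})\simeq\K(X;L)[4]$, and $\K(X;L)[8]\simeq\K(X;L)$.

{\rm (iii)} If $X$ is a compact complex $n$-manifold with a holomorphic involution, then
\[ \K(X;L)^\vee\simeq\K(X;L\otimes\Omega^n_X)[2n]. \]
\label{thom}
\end{prop}

\pf (i) On the gerbe of square roots of $\det E$, the structure group of $E$ lifts to ${\rm Spin}(2r)$ compatibly with the involution. The spin Thom class lies in $KO^{2r}$ \cite{atiyah2}, so it is invariant under conjugation. The element $-1$ acts on it as $-1$. Multiplication by this class is thus a morphism of ${\cal C}$ between the two objects in (i). It is an equivalence by the Thom isomorphism in complex $K$-theory.

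(ii) For $E={\rm sgn}$, the left hand side of (i) is $\K(X;L)[2]$ by \ref{known}(ii). This gives the first equivalence. Applying it twice gives the second.

(iii) By (i), $\K(X;L)[-2]$ is the reduced $K$-theory of the Thom space $X^L$. By equivariant Atiyah duality, its dual is the reduced $K$-theory of $X^{-L-TX}$. Statement (i) extends to virtual bundles, since every linearized bundle on $X$ is a summand of a complex representation of $C_2$. Hence this dual is $\K(X;L\otimes\Omega^n_X)[2n+2]$. \epf

\section{Nef-partitions and dual cones}

Let $\oM$ and $\oN$ be dual lattices of rank $D$.

\begin{dfn}
{\rm A {\em dual pair} consists of the following data:

(i) a strictly convex $D$-dimensional rational polyhedral cone $C\subset\oM_\R$ and its dual cone $C^\vee\subset\oN_\R$;

(ii) simplicial fans $S$ and $T$ with supports $C$ and $C^\vee$, such that each of their sets of primitive generators $A\subset\oM$ and $B\subset\oN$ lies in an affine hyperplane not containing $0$;

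(iii) convex piecewise linear functions $\lambda$ on $C$ and $\lambda'$ on $C^\vee$ whose domains of linearity are the maximal cones of $S$ and of $T$;

(iv) signs $\varepsilon:A\to\{\pm1\}$;

(v) an involution $\iota$ of $\oM$ which, together with its transpose, preserves (i)--(iv).}
\label{pair}
\end{dfn}

We identify a cone $\sigma\in S$ or $\tau\in T$ with its set of generators, so the zero cone is $\emptyset$. We write $\sigma\perp\tau$ if $\langle a,b\rangle=0$ for all $a\in\sigma$, $b\in\tau$. The multiplicity of the eigenvalue $-1$ of $\iota$ on $\oM$ is denoted by $\overline q$.

Let $U_T\subset\C^B$ be the set of points $u$ with $\{b\mid u_b=0\}\in T$. The vectors of $B$ define a homomorphism $\pi:(\C^*)^B\to\oN\otimes\C^*$. The group $(\C^*)^B$ acts on $U_T\times(\oN\otimes\C^*)$ by $g(u,x)=(gu,\pi(g)^{-1}x)$, and the quotient stack $Z$ is the toric orbifold of $T$. Dividing by $\R_{>0}^B$ first, we get
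\[ Z=[\widetilde Z/G],\qquad G=U(1)^B, \]
where $\widetilde Z$ is a manifold with commuting actions of $G$ and $\oN\otimes\C^*$. Each $a\in A$ defines a function $z^a=x^a\prod_bu_b^{\langle a,b\rangle}$ on $Z$. For $0<t<1$ we put
\[ w_a=\varepsilon_a\,t^{\lambda(a)}z^a,\qquad f=\sum_{a\in A}w_a,\qquad Z_+=\{\re f>0\}. \]
We equip $Z$ with the involution $\kappa$ obtained by composing $\iota$ with complex conjugation. Then $w_a(\kappa z)=\overline{w_{\iota a}(z)}$.

Exchanging the two cones, we obtain $Z'=[\widetilde Z'/G']$ with $G'=U(1)^A$, and
\[ f'=\sum_{b\in B}t^{\lambda'(b)}z^b,\qquad Z'_+=\{\re f'>0\}. \]
We equip $Z'$ with the holomorphic involution $\iota$. Let $\overline L_\varepsilon$ be the line bundle of the divisor $\sum_{\varepsilon_a=-1}\{u_a=0\}$ on $Z'$, linearized so that its canonical section is invariant.

\begin{theo}
For every dual pair and all sufficiently small $t>0$, there is an equivalence in ${\cal C}$
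\[ \K(Z',Z'_+;\overline L_\varepsilon)^\vee\simeq\K(Z,Z_+)[D-2\overline q]. \]
\label{cones}
\end{theo}

We now explain how a nef-partition gives a dual pair. Let $M$ and $N$ be dual lattices of rank $d$, and $n=d-r\geq1$. Let $\Delta=\Delta_1+\cdots+\Delta_r\subset M_\R$ and $\nabla=\nabla_1+\cdots+\nabla_r\subset N_\R$ be dual nef-partitions \cite[\S4]{bb}. Choose a projective simplicial fan $\Sigma$ which refines the normal fan of $\Delta$ and has its generators in $\partial\Delta^*$. Each generator lies in exactly one $\nabla_j$ \cite[6.3, 6.4]{bb}. Choose $\Sigma'$ in the same way for $\nabla$. The fans of $MPCP$-desingularizations are examples.

Let $\PP$ and $\PP'$ be the toric orbifolds of $\Sigma$ and $\Sigma'$. The polyhedra $\Delta_i$ define line bundles ${\cal L}_i$ on $\PP$, and $V$ is the zero locus of the section (\ref{eqV}) of $E=\bigoplus{\cal L}_i$. Likewise $W\subset\PP'$ is the zero locus of a section of $E'=\bigoplus{\cal L}'_j$. Quasi-smoothness means that this section is transversal to zero.

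Put $\oM=M\oplus\Z^r$ and $\oN=N\oplus\Z^r$, so that $D=n+2r$. Let $T$ be the fan of the total space of $E^\vee$. Its generators are the vectors $(0,e_j)$ and the vectors $(v,e_j)$, where $v\in\nabla_j$ is a generator of $\Sigma$. Let $S$ be the fan of the total space of $E'^\vee$. The supports of $S$ and $T$ are the cones spanned by $\bigcup\Delta_i\times\{e_i\}$ and by $\bigcup\nabla_j\times\{e_j\}$, and these cones are dual \cite{bb.cones}. We pull back $\lambda$ and $\lambda'$ from invariant strictly convex functions on $\Sigma'$ and $\Sigma$. Finally we put
\[ \varepsilon_{(m,e_i)}=\varepsilon_m,\qquad\varepsilon_{(0,e_i)}=-1, \]
and let $\iota$ permute the $e_i$ as it permutes the $\Delta_i$. This is a dual pair, and $f=\sum p_if_i$, where the $p_i$ are the fibre coordinates of $Z=E^\vee$.

\begin{rem}
{\rm Theorem \ref{cones} also applies to reflexive Gorenstein cones which do not come from nef-partitions, that is, to the generalized Calabi-Yau manifolds of \cite{bb.cones}.}
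\end{rem}

\section{The homotopy type of $(Z,Z_+)$}

\begin{dfn}
{\rm Let $P$ be the set of pairs $(\sigma,\tau)\in S\times T$ with $\sigma\perp\tau$, ordered by
\[ (\sigma,\tau)\leq(\sigma_1,\tau_1)\iff\sigma\subset\sigma_1\mbox{ and }\tau\supset\tau_1. \]
We put $P^+=\{\sigma\neq\emptyset\}\subset P$ and $P^-=\{\tau\neq\emptyset\}\subset P$.}
\end{dfn}

Let $\T=\oN_\R/\oN$. For $\tau\in T$, consider the $G$-space $\Theta_\tau=U(1)^{B\setminus\tau}\times\T$ with the action $g(u,x)=(gu,\pi(g)^{-1}x)$. If $a\perp\tau$, then
\[ \phi_a=\varepsilon_a\,x^a\prod_{b\notin\tau}u_b^{\langle a,b\rangle} \]
is a $G$-invariant function $\Theta_\tau\to U(1)$. For $p=(\sigma,\tau)\in P$ we define
\[ Q(p)=\{\phi_a=1\mbox{ for all }a\in\sigma\}\subset\Theta_\tau. \]
Thus
\begin{equation}
Q(p)=G\times_{U(1)^\tau}\T_\sigma,\qquad\T_\sigma=\{x\in\T\mid x^a=\varepsilon_a\mbox{ for all }a\in\sigma\}.
\label{induced}
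\end{equation}
Forgetting coordinates makes $Q$ a contravariant functor on $P$, and $\kappa$ maps $Q(p)$ to $Q(\iota p)$.

\begin{theo}
For small $t$, the pair $(\widetilde Z,\widetilde Z_+)$ is connected with the pair
\[ \Big(\hocolim_{P^{op}}Q,\ \hocolim_{(P^+)^{op}}Q\Big) \]
by a chain of weak $G$-equivalences which commute with the involutions.
\label{model}
\end{theo}

The proof takes three steps. For each $\sigma\in S$, choose a linear right inverse $R_\sigma:\R^\sigma\to\oN_\R$ of the map $v\mapsto(\langle a,v\rangle)_{a\in\sigma}$, and extend it $\C$-linearly. Choose $c\geq1$ such that $|\langle a,R_\sigma y\rangle|\leq c$ for all $a\in A$, $\sigma\in S$ and $y\in U(1)^\sigma$. Put
\[ \eta=\frac1{2c|A|},\qquad\mu=\max_{a\in A}|w_a|. \]

\begin{prop}
If $t$ is small, then at every point of $\widetilde Z$ the set $\{a\mid|w_a|>\eta\mu/2\}$ is a cone of $S$.
\label{dominant}
\end{prop}

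\pf Let $\alpha\subset A$ be a subset which is not a cone of $S$. Write $\sum_{a\in\alpha}a=\sum_{a\in\sigma}k_aa$ with $\sigma\in S$ and $k_a\geq0$. Then $\sum k_a=|\alpha|$ by \ref{pair}(ii), and
\[ \delta=\sum_{a\in\alpha}\lambda(a)-\sum_{a\in\sigma}k_a\lambda(a)>0 \]
by \ref{pair}(iii). Hence
\[ \prod_{a\in\alpha}|w_a|=t^\delta\prod_{a\in\sigma}|w_a|^{k_a}\leq t^\delta\mu^{|\alpha|}. \]
It suffices to have $t^\delta\leq(\eta/2)^{|\alpha|}$ for each of the finitely many $\alpha$. \epf

From now on $t$ is as in \ref{dominant}. Consider the $G$-invariant open sets
\[ O_a=\{\re w_a>\eta\mu\}\subset\widetilde Z,\qquad O=\bigcup_{a\in A}O_a. \]

\begin{prop}
{\rm (i)} The function $f$ has no critical point where $\mu>0$.

{\rm (ii)} The inclusions of $\widetilde Z_+$ and of $O$ into $\widetilde Z_+\cup O$ are weak $G$-equivalences.
\label{flow}
\end{prop}

\pf There is a bounded smooth $G$-invariant map $\xi:\{\mu>0\}\to\oN_\C$ such that
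\[ \langle a,\xi\rangle=|w_a|/w_a\ \mbox{ whenever }|w_a|\geq\eta\mu,\qquad|\langle a,\xi\rangle|\leq c\ \mbox{ for all }a. \]
Indeed, near a given $G$-orbit we may take $\xi=R_\sigma\big((|w_a|/w_a)_{a\in\sigma}\big)$, where $\sigma$ is the cone that \ref{dominant} attaches to this orbit. The conditions are convex, so the local choices can be glued by an invariant partition of unity.

Through the action of $\oN\otimes\C^*$, the map $\xi$ defines a $G$-equivariant flow on $\{\mu>0\}$. The flow exists for all times $s$, because $\xi$ is bounded. Along it, $\dot w_a=|w_a|$ if $|w_a|\geq\eta\mu$, and $|\dot w_a|\leq c\eta\mu$ otherwise. Therefore
\begin{equation}
\frac d{ds}\re f\geq\frac\mu2,\qquad\dot\mu\leq\max_a\re w_a\leq\mu,
\label{growth}
\end{equation}
where $\dot\mu$ is the right derivative. This proves (i), and shows that $\widetilde Z_+$ is preserved for $s\geq0$.

On $O_a$ the logarithmic derivative of $\re w_a$ is at least $1$, while that of $\mu$ is at most $1$. So $O_a$ is preserved for $s\geq0$. Moreover $\mu\geq\re w_a$ is bounded below along a trajectory in $O_a$. By (\ref{growth}), this trajectory enters $\widetilde Z_+$.

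Conversely, suppose that a trajectory in $\widetilde Z_+$ never enters $O$. Then $\re w_a\leq\eta\mu$ for all $a$. This gives $\dot\mu\leq\eta\mu$ and $\re f\leq\mu/2$. By (\ref{growth}), $\re f$ grows at least like $e^s$, whereas $\mu$ grows at most like $e^{\eta s}$. This contradicts $\re f\leq\mu/2$.

Thus the flow preserves both open sets and moves every compact subset of their union into each of them. The same holds on the fixed locus of every closed subgroup of $G$. This proves (ii). \epf

For $p=(\sigma,\tau)\in P$, let $O(p)$ be the intersection of the chart $\{u_b\neq0\mbox{ for }b\notin\tau\}$ with the sets $O_a$, $a\in\sigma$. Put
\[ Q_\eta(p)=\{\re\phi_a>\eta\mbox{ for all }a\in\sigma\}\subset\Theta_\tau. \]
Taking the arguments of $x$ and of the $u_b$, $b\notin\tau$, defines a map $O(p)\to Q_\eta(p)$.

\begin{prop}
The maps $O(p)\to Q_\eta(p)\leftarrow Q(p)$ are $G$-homotopy equivalences. They are natural in $p$ and commute with the involutions.
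\label{pieces}
\end{prop}

\pf The second assertion is clear. Multiplying the coordinates $u_b$, $b\in\tau$, by a number in $[0,1]$ fixes $w_a$ for $a\in\sigma$ and does not increase $\mu$. So $O(p)$ retracts by deformation onto its intersection with the closed stratum of the chart. This stratum is $\Theta_\tau\times(\oN_\R/\R\tau)$. On it, $\log|w_a|$ is an affine function of the second factor if $a\perp\tau$, and $w_a=0$ otherwise.

The fibre of the intersection over a point of $Q_\eta(p)$ is given by
\[ |w_a|\re\phi_a>\eta|w_{a'}|,\qquad a\in\sigma,\ a'\perp\tau, \]
so it is convex. By convexity of $\lambda$, there is a point of $\oN_\R$ at which $|w_a|=1$ for $a\in\sigma$ and $|w_{a'}|\leq1$ for all $a'$. Its image lies in every fibre. Hence the first map is a $G$-homotopy equivalence.

Finally, translating $x$ by $-sR_\sigma\big((\arg\phi_a/2\pi)_{a\in\sigma}\big)$, $0\leq s\leq1$, retracts $Q_\eta(p)$ onto $Q(p)$. \epf

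\noindent{\bf Proof of Theorem \ref{model}.} By \ref{flow} we may replace $\widetilde Z_+$ by $O$. For $z\in\widetilde Z$ put
\[ \sigma(z)=\{a\mid z\in O_a\},\qquad\tau(z)=\{b\mid u_b=0\}. \]
Then $p(z)=(\sigma(z),\tau(z))$ belongs to $P$, and $z\in O(p)$ if and only if $p\leq p(z)$. Also $z\in O$ if and only if $p(z)\in P^+$. So the sets $O(p)$, $p\in P$, cover $\widetilde Z$, and those with $p\in P^+$ cover $O$. In both covers, the poset of indices of the sets containing a given point has a greatest element.

By the Seifert--van Kampen theorem \cite[A.3.1]{lurie}, applied to each fixed locus, $\widetilde Z$ and $O$ are the homotopy colimits of these covers. Now use \ref{pieces}. \epf

The same proof applies to $(Z',Z'_+)$. Put $\T'=\oM_\R/\oM$. The resulting diagram is
\begin{equation}
Q'(p)=G'\times_{U(1)^\sigma}\T'_\tau,\qquad\T'_\tau=\{y\in\T'\mid y^b=1\mbox{ for all }b\in\tau\}.
\label{induced2}
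\end{equation}
It is {\em covariant} on $P$, and $P^-$ takes the place of $P^+$.

\section{Duality principle for the poset $P$}

For a covariant functor $\F$ from $P$ to spectra, put
\[ \Phi(\F)={\rm fib}\Big(\lim_P\F\to\lim_{P^+}\F\Big),\qquad\Psi(\F)={\rm cofib}\Big(\colim_{P^-}\F\to\colim_P\F\Big). \]

\begin{theo}
There is a natural equivalence
\[ \Psi(\F)\simeq\Phi(\F)\otimes S^{\oN_\R}. \]
If $\F$ is a diagram of $KU$-modules with a semilinear involution covering $\iota$, it is an equivalence in ${\cal C}$.
\label{poset}
\end{theo}

Equivalences of this kind are known for face posets of spheres \cite{aoki}. The poset $P$ is not of that form, and the duality of $C$ and $C^\vee$ enters the proof.

Let $\Sp$ be the sphere spectrum. For $p\in P$, let $I_p$ be the functor which equals $\Sp$ on the elements $\leq p$ and $0$ elsewhere. Then $\omega(p)=\Psi(I_p)$ is a contravariant functor from $P$ to finite spectra. Put $o=(\emptyset,\emptyset)$. The elements $\leq o$ are exactly those outside $P^+$.

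\begin{prop}
{\rm (i)} If $p\in P^+$, then $\omega(p)\simeq0$.

{\rm (ii)} If $p\leq o$, then $\omega(o)\to\omega(p)$ is an equivalence.

{\rm (iii)} $\omega(o)\simeq S^{\oN_\R}$, compatibly with $\iota$.
\label{omega}
\end{prop}

\pf The projection $P\to T^{op}$ is a cocartesian fibration. Its fibre over $\tau$ consists of the cones of $S$ lying in the face $\theta(\tau)=C\cap\tau^\perp$ of $C$. So we can compute $\Psi$ by first taking colimits along the fibres.

Let $p=(\sigma_0,\tau_0)$. For a face $\theta$ of $C$, let $Y_\theta$ be the order complex of $\{\sigma\in S\mid\sigma\subset\theta,\ \sigma\not\subset\sigma_0\}$. The colimit of $I_p$ along the fibre over $\tau$ is $0$ if $\tau\not\supset\tau_0$. If $\tau\supset\tau_0$, it is the cofibre of the map from the unreduced suspension spectrum of $Y_{\theta(\tau)}$ to $\Sp$.

Let $p=o$. Then $Y_\theta$ is empty for $\theta=0$, and is a ball otherwise. The fibrewise colimit is therefore $\Sp$ for those $\tau$ which meet the interior of $C^\vee$, and $0$ for the others. So $\omega(o)$ is the suspension of $\Pi/\partial\Pi$, where $\Pi={\rm Conv}(B)$ is the cross-section of $C^\vee$. This proves (iii).

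It is enough to check (i) and (ii) in integral homology. Put
\[ H(\theta)={\rm Cone}\big(C_*(Y_\theta)\to\Z\big). \]
The homology of $\omega(p)$ is that of the total complex
\[ C_1=\bigoplus_{\tau\supset\tau_0}H(\theta(\tau))[\,|\tau|\,]. \]
Here we use the boundary operator of the fan $T$ and discard the faces not containing $\tau_0$. The faces $\varphi$ of $C^\vee$ give in the same way a complex
\[ C_2=\bigoplus_{\varphi\supset\tau_0}H(C\cap\varphi^\perp)[\dim\varphi]. \]
Subdivision defines a chain map $C_2\to C_1$.

We claim that it is a quasi-isomorphism. Filter $C_2$ by $\dim\varphi$, and $C_1$ by the dimension of the smallest face of $C^\vee$ containing $\tau$. On the graded piece belonging to $\varphi$, our map is the tensor product of $H(C\cap\varphi^\perp)$ with the fundamental class
\[ \Z[\dim\varphi]\to C_*^{BM}\big(\varphi^\circ\cap{\rm St}(\tau_0)\big), \]
where ${\rm St}(\tau_0)$ is the open star of $\tau_0$ in $T$. This star is star-shaped about a relative interior point $v$ of the cone $\tau_0$. Shrinking towards $v$ shows that the manifold $\varphi^\circ\cap{\rm St}(\tau_0)$ has the homotopy type of the intersection of $\varphi^\circ$ with a small ball around $v$. So it is contractible, and its fundamental class generates its Borel--Moore homology. The claim follows.

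If $\sigma_0=\emptyset$, then $H(\theta)$ is acyclic for $\theta\neq0$, and only $\varphi=C^\vee$ contributes to the homology of $C_2$. This term does not depend on $\tau_0$, which gives (ii).

Now let $\sigma_0\neq\emptyset$, and put $\theta_0=\theta(\tau_0)\supset\sigma_0$. The faces $\varphi\supset\tau_0$ form the face poset of a strictly convex cone, and $\varphi\mapsto C\cap\varphi^\perp$ is an order reversing bijection onto the faces of $\theta_0$. Hence $C_2$ is, up to a shift, the cellular complex which computes
\[ {\rm cofib}\Big(\colim_{\theta\subsetneq\theta_0}H(\theta)\to H(\theta_0)\Big). \]
The poset of proper faces of $\theta_0$ has the least element $0$, so the constant terms $\Z$ cancel. The homotopy colimit of the complexes $Y_\theta$, $\theta\subsetneq\theta_0$, is their union, since each simplex of the union lies in a smallest one of them.

Let $\Gamma$ be the cross-section of $\theta_0$ and $\gamma={\rm Conv}(\sigma_0)\subset\Gamma$. The pair $(Y_{\theta_0},\bigcup_{\theta\subsetneq\theta_0}Y_\theta)$ is a deformation retract of $(\Gamma\setminus\gamma,\partial\Gamma\setminus\gamma)$. By Lefschetz duality,
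\[ H_i(\Gamma\setminus\gamma,\partial\Gamma\setminus\gamma)\cong H^{\dim\Gamma-i}(\Gamma,\gamma). \]
These groups vanish, because $\Gamma$ and $\gamma$ are nonempty and convex. This proves (i). \epf

\noindent{\bf Proof of Theorem \ref{poset}.} By the Yoneda lemma, $\F$ is the end $\int_p\F(p)\otimes I_p$. This is a finite limit, so it commutes with $\Psi$:
\[ \Psi(\F)\simeq\int_p\F(p)\otimes\omega(p). \]
Let $h$ be the contravariant functor freely generated by $o$. It equals $\Sp$ on the elements $\leq o$ and $0$ on $P^+$, and it is the pointwise dual of $I_o$. By \ref{omega}, the canonical map $h\otimes\omega(o)\to\omega$ is an equivalence. Hence
\[ \Psi(\F)\simeq{\rm Map}(I_o,\F)\otimes S^{\oN_\R}. \]
The functor $I_o$ is the cofibre of $j_!\Sp\to\Sp$, where $j$ is the inclusion of the upper set $P^+$. Therefore ${\rm Map}(I_o,\F)=\Phi(\F)$.

All the maps used, apart from the equivalence \ref{omega}(iii), are canonically attached to the triple $(P,P^+,P^-)$ and the element $o$. These are preserved by $\iota$, which gives the last assertion. \epf

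\section{Fourier transform of the diagram}

The gerbe of square roots of $\overline L_\varepsilon$ is $[\widetilde Z'/\widetilde G']$, where
\[ \widetilde G'=\big(\R^A\times\{\pm1\}\big)\Big/\Big\{\Big(l,\prod_a\varepsilon_a^{l_a}\Big)\ \Big|\ l\in\Z^A\Big\} \]
is a double cover of $G'$. Let $\K^-_{\widetilde G'}$ be the summand of $\K_{\widetilde G'}$ on which $(0,-1)$ acts as $-1$. Put
\[ \F(p)=\K_G(Q(p)),\qquad\F'(p)=\K^-_{\widetilde G'}(Q'(p)). \]
Then $\F$ and $\F'^\vee$ are covariant diagrams on $P$ with semilinear involutions.

\begin{theo}
There is an equivalence $\F'^\vee\simeq\F$ compatible with the involutions.
\label{fourier}
\end{theo}

Write $e(s)=\exp(2\pi is)$. The Poincar\'e bundle ${\cal P}$ on $\T\times\T'$ is the quotient of $\oN_\R\times\oM_\R\times\C$ by the action
\[ (x,y,\zeta)\mapsto(x+k,\,y+l,\,e(\langle l,x\rangle)\zeta),\qquad(k,l)\in\oN\times\oM. \]
For $u\in\oM_\R$ and $v\in\oN_\R$, the maps
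\[ \alpha_u(x,y,\zeta)=(x,y+u,\zeta),\qquad\beta_v(x,y,\zeta)=(x+v,\,y,\,e(\langle y,v\rangle)\zeta) \]
commute with this action, so they act on ${\cal P}$. They are additive in $u$ and in $v$. The following properties are immediate from the formulas:

(a) $\alpha_u$ and $\beta_v$ commute if $\langle u,v\rangle=0$;

(b) for $a\in\oM$ and $b\in\oN$, the maps $\alpha_a$ and $\beta_b$ are the multiplications by $x^{-a}$ and by $y^b$;

(c) $(x,y,\zeta)\mapsto(-\iota x,\iota y,\overline\zeta)$ is an anti-linear involution of ${\cal P}$ covering $\kappa\times\iota$, and it conjugates $\alpha_u$ and $\beta_v$ into $\alpha_{\iota u}$ and $\beta_{-\iota v}$.

\begin{prop}
For $p'\leq p$, the space $Q(p)\times Q'(p')$ carries a $G\times\widetilde G'$-equivariant line bundle ${\cal P}(p',p)$ on which $(0,-1)$ acts as $-1$. These bundles are strictly compatible with pullback when the interval $[p',p]$ is enlarged, and the involution lifts anti-linearly to the whole system.
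\label{bundles}
\end{prop}

\pf Let $p=(\sigma,\tau)$ and $p'=(\sigma',\tau')$, so that $\sigma'\subset\sigma$ and $\tau\subset\tau'$. Restrict ${\cal P}$ to $\T_\sigma\times\T'_{\tau'}$. Let $s\in\R^\tau$ act by $\beta_{-\sum s_bb}$, and $s'\in\R^{\sigma'}$ by $\alpha_{-\sum s'_aa}$. These actions preserve $\T_\sigma\times\T'_{\tau'}$, since $\sigma\perp\tau$ and $\sigma'\perp\tau'$. They commute by (a), since $\sigma'\perp\tau$.

By (b), the lattice $\Z^\tau$ acts trivially, because $\tau\subset\tau'$. An element $l\in\Z^{\sigma'}$ acts by $\prod\varepsilon_a^{l_a}$, because $\sigma'\subset\sigma$. So we obtain an action of the product of $U(1)^\tau$ with the preimage of $U(1)^{\sigma'}$ in $\widetilde G'$. We induce it up to $G\times\widetilde G'$, using (\ref{induced}) and (\ref{induced2}).

Enlarging the interval amounts to restricting the same formulas to a subspace and a subgroup. The lift of the involution is given by (c). \epf

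\begin{prop}
The modules $\F(p)$ and $\F'(p')$ are free of finite rank over $KU$, and the exterior product
\[ \F(p)\otimes_{KU}\F'(p')\to\K^-_{G\times\widetilde G'}\big(Q(p)\times Q'(p')\big) \]
is an equivalence. The class of ${\cal P}(p,p)$ defines an equivalence $\F'(p)^\vee\to\F(p)$.
\label{perfect}
\end{prop}

\pf The involutions play no role here. Let $p=(\sigma,\tau)$, and choose $x_0\in\oN_\R$ with image in $\T_\sigma$. The restriction of ${\cal P}$ to $\{x_0\}\times\T'_\tau$ gives a $\widetilde G'$-equivariant line bundle on $Q'(p)$ on which $(0,-1)$ acts as $-1$. Tensoring with it identifies $\K_{G'}(Q'(p))$ with $\F'(p)$. Translation by $x_0$ changes ${\cal P}(p,p)$ by exactly this bundle. So we may assume that $\varepsilon_a=1$ for $a\in\sigma$.

The two orbifolds $[Q(p)/G]$ and $[Q'(p)/G']$, and the line bundle on their product, now depend only on the complex of lattices
\[ \Z^\sigma\to\oM\to\Z^\tau. \]
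Direct sums of complexes correspond to products. The first map is injective and the second has finite cokernel. Hence the complex is a direct sum of complexes of three kinds.

{\bf Case 1.} $0\to\Z\to0$. Both orbifolds are circles. The class of the bundle is $1\otimes1\pm\vartheta\otimes\vartheta'$, where $\vartheta$ and $\vartheta'$ generate the two groups $K^1$.

{\bf Case 2.} $\Z\stackrel k\to\Z\to0$ with $k\geq1$. The first orbifold consists of the $k$ points $x=j/k$. The second is a point with stabilizer $\Z/k$. By (b), the restrictions of the bundle to the $k$ points are the $k$ characters of $\Z/k$.

{\bf Case 3.} $0\to\Z\stackrel k\to\Z$ with $k\geq1$. This is Case 2 with the two orbifolds exchanged.

In each case the class of the bundle is a perfect copairing. The K\"unneth formula holds for products of circles, finite sets and classifying stacks of finite groups, and their $K$-groups are free. All the assertions follow. \epf

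\noindent{\bf Proof of Theorem \ref{fourier}.} Take the homotopy colimit of the spaces $Q(p)\times Q'(p')$ over the poset of intervals $p'\leq p$. It is a compact $G\times\widetilde G'$-space with an involution. The homotopy colimit of the unit circle bundles of the ${\cal P}(p',p)$ is a principal circle bundle over it. So \ref{bundles} gives an equivariant Real line bundle on this space. By \ref{perfect}, its class is a homotopy fixed point of
\[ \lim_{p'\leq p}\F(p)\otimes_{KU}\F'(p')\simeq\int_p{\rm Map}_{KU}\big(\F'(p)^\vee,\F(p)\big). \]
Such a point is a morphism $\F'^\vee\to\F$ compatible with the involutions. Its value at $p$ is given by ${\cal P}(p,p)$, and is an equivalence by \ref{perfect}. \epf

\section{Mirror duality for $KR$-theory}

\noindent{\bf Proof of Theorem \ref{cones}.} Theorem \ref{model} gives $\K(Z,Z_+)\simeq\Phi(\F)$. Its analogue for $Z'$ presents $\K(Z',Z'_+;\overline L_\varepsilon)$ as the fibre of
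\[ \lim_{P^{op}}\F'\to\lim_{(P^-)^{op}}\F'. \]
The limits are finite, so the dual of this fibre is $\Psi(\F'^\vee)$. By \ref{fourier}, \ref{poset} and \ref{known}(ii),
\[ \Psi(\F'^\vee)\simeq\Psi(\F)\simeq\Phi(\F)\otimes S^{\oN_\R}\simeq\Phi(\F)[D-2\overline q]. \]
\epf

\noindent{\bf Proof of Theorem \ref{main}.} Consider the dual pair attached to the nef-partition in section 3. The function $\mu$ vanishes only on the zero section of $Z=E^\vee$. By \ref{flow}(i), $f=\sum p_if_i$ has no critical point outside the zero section. This says that $(f_1,\ldots,f_r)$ is transversal to zero. So $V$ is a suborbifold of $\PP$ with normal bundle $E|_V$.

The projection $Z\to\PP$ maps $Z_+$ onto $\PP\setminus V$, and its fibres are open half-spaces. The bundle $E$ is Real. Hence, by \ref{known}(ii),
\[ \K(Z,Z_+)\simeq\K(\PP,\PP\setminus V)\simeq\K(V). \]

In the same way, $f'$ defines an $\iota$-invariant transversal section of $E'$. Such sections form a Zariski open subset of a complex vector space, which is connected. So their zero loci are equivariantly isotopic, and we may assume that $W$ is defined by $f'$. The bundle $E'$ is linearized. By \ref{thom}(i),
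\[ \K(Z',Z'_+;\overline L_\varepsilon)\simeq\K(W;\overline L_\varepsilon\otimes\det E')[-2r]. \]

Let $q_2$ be the number of transpositions of the indices $i$ under $\iota$. Then $\overline q=q+2q_2$. The divisor of $Z'$ corresponding to $(0,e_i)$ has the class $({\cal L}'_i)^{-1}$. The natural linearizations of $\det E'$ and of $\bigotimes{\cal L}'_i$ differ by $(-1)^{q_2}$. Since $\varepsilon_{(0,e_i)}=-1$, we get
\[ \overline L_\varepsilon\otimes\det E'\cong L_\varepsilon\otimes{\rm sgn}^{q_2} \]
on the zero section. Now \ref{cones} and \ref{thom}(ii) give
\[ \K(W;L_\varepsilon)^\vee[2r-4q_2]\simeq\K(V)[n+2r-2q-4q_2], \]
that is,
\begin{equation}
\K(W;L_\varepsilon)^\vee\simeq\K(V)[n-2q].
\label{final}
\end{equation}
Taking homotopy fixed points, we obtain the first statement.

The bundle $\Omega^n_W$ is trivialized by the residue of the invariant volume form of the torus divided by the product of the $r$ equations. The involution multiplies this residue by $\det(\iota|\oM)=(-1)^q$. If $W$ is a manifold, then \ref{thom}(ii) and (iii) identify the left hand side of (\ref{final}) with $\K(W;L_\varepsilon)[2n+4q]$. So $\K(V)\simeq\K(W;L_\varepsilon)[n+6q]$. The second statement follows, since $6q\equiv-2q$ modulo $8$. \epf

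Corollary \ref{typeI} is the case $\iota={\rm id}$.

\begin{coro}
The groups $KR^*(V,\kappa)$ do not depend on the invariant fan $\Sigma$ used to desingularize $V$. If $\iota={\rm id}$ and $W$ is a manifold, they depend on the signs only through the class $w_2(L_\varepsilon)\in H^2(W,\Z/2)$.
\end{coro}

\pf Both assertions hold for the right hand side of (\ref{final}). \epf

\section{Threefolds and hypersurfaces in $\PP^d$}

Let $X$ be a smooth projective variety over $\R$. By a theorem of Karoubi and Weibel \cite[4.8]{kw}, its algebraic $K$-group $K_i(X;\Z/2^\nu)$ is isomorphic to $KR^{-i}(X(\C);\Z/2^\nu)$ for $i\geq\dim X$. Since (\ref{final}) is an equivalence of spectra, it also holds with finite coefficients. This gives:

\begin{coro}
Assume that $V$ and $W$ are manifolds, $\iota={\rm id}$ and all $\varepsilon_m=1$. Then the algebraic $K$-groups of the real variety $V$ are
\[ K_i(V;\Z/2^\nu)\cong KO^{n-i}(W;\Z/2^\nu),\qquad i\geq n. \]
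\end{coro}

For threefolds the answer can be written down. Let $KO^j$ and $K^j$ denote the groups of a point.

\begin{prop}
Let $n=3$, $\iota={\rm id}$ and all $\varepsilon_m=1$. Assume that $W$ is a simply connected manifold with torsion free homology and Betti numbers $b_i$. Let $\rho$ be the rank of the squaring map $H^2(W,\Z/2)\to H^4(W,\Z/2)$. Then
\[ KR^k(V)\cong KO^{k-3}\oplus KO^{k+3}\oplus(KO^{k-1}\oplus KO^{k+1})^{b_2-\rho}\oplus(K^{k-1})^\rho\oplus(KO^k)^{b_3}. \]
\label{three}
\end{prop}

\pf We have to compute $KO_{3-k}(W)$. Choose a cell structure with $b_i$ cells of dimension $i$. The manifold $W$ is spin, so its top cell splits off in $KO$-homology. Stably, the only nontrivial attaching maps in the $4$-skeleton are Hopf maps from the $4$-cells to the $2$-cells, and their matrix is that of $Sq^2$. After a change of bases, the $4$-skeleton is stably a wedge of $\rho$ copies of $\C\PP^2$, $b_2-\rho$ copies of $S^2\vee S^4$, and $b_3$ copies of $S^3$. It remains to use Wood's equivalence $KO\wedge\C\PP^2\simeq KU[2]$. \epf

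\begin{exam}
{\sl Plane cubics.}
{\rm Let $V$ be the curve $t(\varepsilon_1X_1+\varepsilon_2X_2+\varepsilon_3X_1^{-1}X_2^{-1})=1$, so that $W$ is a cubic in $\PP^2$. If $\varepsilon_1\varepsilon_2\varepsilon_3=1$, then $V(\R)$ has two components and $L_\varepsilon$ has even degree on $W$. Otherwise $V(\R)$ is connected and the degree is odd. So $KR^k(V)$ is the untwisted group $KO^{k+1}$ of a $2$-torus in the first case, and the twisted one in the second. This agrees with the T-duality of elliptic orientifolds \cite{dmr}.}
\end{exam}

\begin{exam}
{\sl The quintic.}
{\rm Let $\iota$ be a product of $q\in\{0,1,2\}$ disjoint transpositions of the coordinates of $\PP^4$, and $W$ a smooth quintic with $\iota$-invariant equation. The fixed locus is $W$ for $q=0$, a surface and a point for $q=1$, and two curves for $q=2$. These are orientifolds considered in \cite{bh}. Let $V$ be the quotient orbifold of
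\[ t(y_1^5+\cdots+y_5^5)=y_1\cdots y_5 \]
by $(\Z/5)^3$, with $\kappa(y)=\iota(\overline y)$. Then for small $t>0$
\[ KR^k(V,\kappa)\cong KR^{k+3-2q}(W,\iota). \]
For $q=0$ we may replace $V$ by any $MPCP$-desingularization. Here $b_2=\rho=1$ and $b_3=204$. By \ref{three}, the real mirror quintic has
\[ KR^k(V)\cong KO^{k-3}\oplus KO^{k+3}\oplus K^{k-1}\oplus(KO^k)^{204}. \]
For instance, $KR^0(V)\cong\Z^{204}$ and $KR^1(V)\cong\Z^2\oplus\Z/2$.}
\end{exam}

\end{document}
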